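\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theo}{Theorem}
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Prop}[Theo]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\bc}{\mathbf c}
\newcommand{\bC}{\mathbf C}
\newcommand{\bX}{\mathbf X}
\newcommand{\D}{\mathsf D}
\newcommand{\V}{\mathsf V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\MC}{\mathrm{MC}}

\title{The birth of the giant component in preferential attachment\\ and other growing random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider percolation on preferential attachment graphs whose degrees have finite variance, together with three related growing random graphs. We show that the giant component is born in a window of width $(\log n)^{-3}$, which lies at a distance of order $(\log n)^{-2}$ above the critical point. In this window the largest components have order $\sqrt n$. Their rescaled sizes converge to an eternal multiplicative coalescent with no Brownian part, whose parameters are random and are determined by the critical graph. We also find the limit law of the component sizes at the critical point and throughout the near-critical range below the window. The proof has parallels with the method by which Berestycki, Berestycki and Schweinsberg studied branching Brownian motion with absorption.
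\end{abstract}

\tableofcontents

\section{Introduction}

A preferential attachment graph is built one vertex at a time. Fix an integer $m\ge2$ and a real number $\delta>0$. At time $1$ there is one vertex, carrying $m$ loops. Vertex $n+1$ sends $m$ edges, one after another, to $\{1,\dots,n\}$, and each edge chooses its endpoint with probability proportional to the current degree plus $\delta$. Models of this kind were popularized by Barab\'asi and Albert \cite{BA}. The condition $\delta>0$ means that the limiting degree distribution has finite variance.

Keep each edge independently with probability $p$. Let $\bC(n,p)$ be the sequence of component sizes of the resulting graph on $n$ vertices, in decreasing order and followed by zeros. Hazra, van der Hofstad and Ray \cite{HHR} proved that the threshold for a giant component is
\begin{equation}\label{pc}
p_c=\frac{\delta}{2\big(m\nu+\sqrt{m(m-1)\nu(\nu+1)}\big)},\qquad \nu=m+\delta .
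\end{equation}

We want to understand how the giant component is formed. For the Erd\H{o}s--R\'enyi graph, Aldous \cite{Ald} showed that there is a narrow window of parameters in which many components have comparable sizes and merge according to the multiplicative coalescent. There are similar theorems for many other static graphs, including graphs with power-law degrees \cite{BHL}. Growing graphs behave differently. Their transition has infinite order, and the mean size of the component of a typical vertex is still finite at $p_c$. To our knowledge, no analog of Aldous's theorem was known for any of them.

Put $\sigma=\delta\sqrt{m(m-1)\nu(\nu+1)}/(2m+\delta)^2$, and write
\begin{equation}\label{window}
p_n=p_c+\frac{\pi^2}{\sigma(\log n)^2}+\frac{2\pi^2t_n}{\sigma(\log n)^3}.
\end{equation}
The following statement is made precise in Theorem~\ref{main} and Corollary~\ref{cor}.

\medskip\noindent\textbf{Main result.} \emph{If $t_n\to t$, then $\bC(n,p_n)/\sqrt n$ converges in distribution to a constant multiple of the state at time $t$ of an eternal multiplicative coalescent.}
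\medskip

The window is much narrower than its distance from $p_c$. The limit also remembers the beginning of the growth. The components of the oldest vertices acquire random amplitudes early on and keep them until the window is reached, where they become the parameters of the coalescent.

\subsection{Related models and earlier work}\label{models}

Our results hold for three further models.

In the \emph{uniform attachment graph}, each of the $m\ge2$ edges of vertex $n+1$ goes to an independent uniform vertex of $\{1,\dots,n\}$ and is kept with probability $p$.

In the \emph{CHKNS model} of Callaway, Hopcroft, Kleinberg, Newman and Strogatz \cite{CHKNS}, each step adds a vertex and then, with probability $p$, an edge between two independent uniform vertices.

In the \emph{$\gamma$-model}, where $0\le\gamma<1/2$, vertices $i<j$ are joined independently with probability $p\,i^{-\gamma}j^{\gamma-1}$. For $\gamma=0$ this is the uniformly grown graph of Dubins; see \cite{Shepp,BJR}.

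To each model we attach a polynomial $\omega^2=\omega^2(p)$:
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{ll}
\hline
preferential attachment & $\big[m(m-1)\nu(\nu+1)p^2-(\delta/2-m\nu p)^2\big]/(2m+\delta)^2$\\
uniform attachment & $m(m-1)p^2-(1/2-mp)^2$\\
CHKNS model & $2p-1/4$\\
$\gamma$-model & $(1-2\gamma)\big(p-(1-2\gamma)/4\big)$\\
\hline
\end{tabular}
\end{center}
In each case $p_c$ is the smallest positive zero of $\omega^2$, and $\sigma>0$ denotes the derivative of $\omega^2$ at $p_c$. This agrees with the formulas above.

The infinite order of the transition was predicted in \cite{CHKNS,DMS}. Rigorous results on the size of the giant component for fixed $p>p_c$ are in \cite{BJR,BR,Rio,EMO}. For fixed $p<p_c$, the largest component has polynomial size. This was studied by M\"orters and Schleicher \cite{MS} for the $\gamma$-model, and by Banerjee, Bhamidi, van der Hofstad and Ray \cite{BBHR} for uniform attachment. Bollob\'as, Janson and Riordan \cite{BJR} found the scale $\sqrt n/\log n$ in the critical uniformly grown graph.

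The closest earlier work is that of Jorritsma, Maillard and M\"orters \cite{JMM} on the $\gamma$-model. By comparison with branching random walks killed outside an interval, they proved that the largest component has order $\sqrt n/\log n$ when $\sigma(p_n-p_c)(\log n)^2$ stays in a compact subset of $(-\infty,\pi^2)$. They also found its order in the barely subcritical range, and they discovered a secondary transition at $\pi^2$. Theorem~\ref{below} replaces these orders of magnitude by a limit law for all the large components. Theorem~\ref{main} resolves the secondary transition and gives its scaling limit. Neither theorem needs independent edges.

\subsection{The multiplicative coalescent}

Let $\ell^r_\downarrow$ be the set of nonincreasing nonnegative sequences in $\ell^r$. Given $\bx\in\ell^2_\downarrow$ and $q\ge0$, join $i$ and $j$ independently with probability $1-e^{-qx_ix_j}$. Let $\MC(\bx,q)$ list the sums of the $x_i$ over the components, in decreasing order. Aldous \cite[Proposition 5]{Ald} proved that this defines a Markov process on $\ell^2_\downarrow$, the multiplicative coalescent, and that the law of $\MC(\bx,q)$ is continuous in $\bx$.

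A multiplicative coalescent indexed by $t\in\R$ is called eternal. Aldous and Limic \cite[Theorems 2--4]{AL} proved that every eternal multiplicative coalescent is a mixture of constant processes $(y,0,0,\dots)$ and of processes with laws $\mu(\kappa,\tau,\bc)$. Here $\kappa\ge0$, $\tau\in\R$ and $\bc\in\ell^3_\downarrow$, with $\bc\notin\ell^2$ if $\kappa=0$. Under $\mu(\kappa,\tau,\bc)$, almost surely as $t\to-\infty$,
\begin{equation}\label{entrance}
t+\frac1{\|\bX(t)\|_2^2}\to\tau,\qquad |t|X_j(t)\to c_j,\qquad |t|^3\|\bX(t)\|_3^3\to\kappa+\|\bc\|_3^3 .
\end{equation}
Under $\mu(0,\tau,\bc)$, the state $\bX(t)$ is distributed as the ranked lengths of the excursions above past minima of
\begin{equation}\label{levy}
s\mapsto (t-\tau)s+\sum_{j\ge1}\big(c_j\mathbf 1_{\{\mathrm e_j\le s\}}-c_j^2s\big),
\end{equation}
where the $\mathrm e_j$ are independent exponential variables with rates $c_j$.

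\subsection{Main results}

The following statements apply to each of the four models. Define
\[
\psi(s)=\frac{\sin(\omega s)}{\omega},\qquad
L=\begin{cases}\pi/\omega&\text{if }\omega^2>0,\\ \infty&\text{if }\omega^2\le0.\end{cases}
\]
Both depend on $p$. We read $\psi(s)$ as $s$ if $\omega^2=0$, and as $\sinh(|\omega|s)/|\omega|$ if $\omega^2<0$. The constant $\varrho>0$ is given by \eqref{rho}.

The first result concerns the critical graph as it grows.

\begin{Prop}\label{critical}
There is a random sequence $\bc$, almost surely in $\ell^3_\downarrow$ and not in $\ell^2$, such that
\[
\frac{\log n}{\sqrt n}\,\bC(n,p_c)\to\varrho\,\bc\qquad\text{in probability in }\ell^3 .
\]
\end{Prop}

The same sequence describes the components all the way up to the window.

\begin{Theo}\label{below}
Suppose that $p_n\to p_c$ and $L(p_n)-\log n\to\infty$. Then, with $\psi$ taken at $p_n$,
\[
\frac{\psi(\log n)}{\sqrt n}\,\bC(n,p_n)\to\varrho\,\bc\qquad\text{in distribution in }\ell^3 .
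\]
\end{Theo}

Inside the window we need a second function of the critical graph. It is a real random variable $\tau$, defined in \eqref{tau}.

\begin{Theo}\label{main}
Given $(\tau,\bc)$, let $\bX$ have law $\mu(0,\tau,\bc)$. Let $p\downarrow p_c$, and let $n_i=n_i(p)$ be integers with $\log n_i-L(p)\to t_i$, where $t_1<\dots<t_l$. Then
\[
\bigg(\frac{\bC(n_i,p)}{\sqrt{n_i}}\bigg)_{i=1}^l\to\big(\varrho\,\bX(t_i)\big)_{i=1}^l\qquad\text{in distribution in }(\ell^3)^l .
\]
\end{Theo}

Thus time in the coalescent is the logarithm of the number of vertices. In terms of $p$, we obtain the following.

\begin{Cor}\label{cor}
Let $p_n\to p_c$, and define $t_n$ by \eqref{window}. If $t_n\to t\in\R$, then $\bC(n,p_n)/\sqrt n\to\varrho\,\bX(t)$ in distribution in $\ell^3$. The size of the largest component divided by $\sqrt n$ tends in probability to $0$ if $t_n\to-\infty$, and to $\infty$ if $t_n\to\infty$.
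\end{Cor}

\subsection{Overview of the proofs}

The plan resembles, and its separate treatment of the oldest vertices follows, the work of Berestycki, Berestycki and Schweinsberg \cite{BBS} on near-critical branching Brownian motion with absorption. They choose the width $L$ of a strip so that the lowest Dirichlet mode neither grows nor decays. This makes a sine-weighted population size a martingale. First and second moments show that the particles which keep away from the top of the strip behave almost deterministically. The few particles which come near the top are handled separately, by comparison with an exactly critical process. The contribution of each is Neveu's limit $W=\lim_y ye^{-\sqrt2y}Z_y$, where $Z_y$ counts the descendants absorbed at depth $y$ \cite{Nev}.

To see the connection, place vertex $i$ at height $\log(n/i)$. The exploration of a component then resembles a branching random walk in a strip of width $\log n$, with the oldest vertices at the top. The window is where this width equals $L$. Increasing $n$ corresponds to increasing Neveu's depth $y$, and we use $n$ as the time parameter.

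In Section~\ref{sec2} we describe the four models as systems of merging clusters, and compute first and second moments for one step. A weighted sum $u$ of squared cluster sizes, shifted by a constant, approximately solves $u'=u^2+\omega^2$ in the time $\log n$. The solution is $-\psi'/\psi$. In Section~\ref{sec3} we show that multiplying the cluster masses by $\psi$ turns them into approximate martingales, which hardly move while no cluster is too large.

In Section~\ref{sec4} we set the oldest vertices apart, by cutting them into very small pieces. The estimates of Section~\ref{sec3} apply to the cut process. Restoring the old vertices in the critical graph produces the amplitudes $c_j$, which play the role of $W$. In Section~\ref{sec5} the sine martingales carry these amplitudes across the strip. This gives Proposition~\ref{critical} and Theorem~\ref{below}.

In Section~\ref{sec6} we follow the graph through the window. Here the small components keep a nonvanishing share of the sum of squares, so the usual criteria for convergence to the multiplicative coalescent do not apply. We show that they act on the large components through a dilation and a change of time. The fact that $\bc\notin\ell^2$ then forces both to be trivial.

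The differential equation for $u$ goes back to \cite{CHKNS}. Martingales for the sizes of growing components were used in the subcritical regime in \cite{BBHR}. The strategy of following sums of squares and cubes up to the start of a critical window is that of \cite{Ald,AL,BBW}.

\subsection{Notational conventions and index of notation}

The letter $C$ and the symbol $O(\cdot)$ refer to constants that may depend on the model, and on a bound $\Lambda$ when one is in force. They do not depend on $n$, or on $p$ in a small neighborhood of $p_c$.

\begin{center}
\begin{tabular}{ll}
\hline
$A,B,Q$ & coefficients of a growth scheme; see \eqref{coef}\\
$x(\cK)$, $v(\cK)$ & mass and rescaled number of vertices of a cluster $\cK$\\
$\bx(n)$ & cluster masses at time $n$, in decreasing order\\
$S_r$, $S$, $h$, $u$, $R$ & sums over the clusters; see \eqref{sums}\\
$y$, $z$ & mass and rescaled number of vertices of a family\\
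$\D$, $\V$ & first and second moments of one step, multiplied by $n$\\
$\eps$ & $n^{-1/2}$\\
$d$ & contribution of the small clusters to $u$; see \eqref{dust}\\
\hline
\end{tabular}
\end{center}

\section{The graph as a system of merging clusters}\label{sec2}

\subsection{Growth schemes}

At time $n\ge1$, a \emph{growth scheme} consists of an interval $\Omega_n$ of length $n$, partitioned into finitely many measurable sets called \emph{clusters}. We refer to length as \emph{weight}. At time $1$ there is one cluster. The step from $n$ to $n+1$ has three parts.
\begin{enumerate}
\item A \emph{pattern} is drawn independently of the past. It is a finite list of \emph{groups} $g=1,2,\dots$, each with an integer $k_g\ge0$ and a weight $w_g\ge0$. We require that $k_g\ge1$ for $g\ge2$, that at most one $k_g$ exceed $1$, and that $\sum_gw_g=\alpha_n$ depend only on $n$.
\item Group $g$ draws $k_g$ uniform points of $\Omega_n$, all points being independent. A new piece of weight $w_g$ is appended to $\Omega_n$ and merged with the clusters containing these points. If $k_g=0$, the piece forms a new cluster.
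\item The interval is stretched by the factor $(n+1)/(n+\alpha_n)$.
\end{enumerate}
We regard vertex $1$ as spread uniformly over $\Omega_1$, and vertex $n+1$ as spread uniformly over the piece of group $1$. The number of vertices $|Y|$ is then defined for every measurable $Y\subset\Omega_n$.

The law of the pattern depends on $n$ and $p$. We assume the following, uniformly for $p$ near $p_c$.
\begin{enumerate}
\item[(H1)] The weight $w_1$ is bounded below by a positive constant, and each moment of $k=\sum_gk_g$ is bounded in $n$. The pattern takes values in a fixed countable set, with probabilities that are continuous in $p$.
\item[(H2)] There are a constant $\alpha\le1$ and continuous functions $A,B,Q,\bar k,\bar w$ of $p$ such that, up to errors $O(n^{-1/2})$, we have $\alpha_n=\alpha$, $E k_1=\bar k$, $Ew_1=\bar w$ and
\begin{equation}\label{coef}
E\sum_gk_g(k_g-1)=A,\qquad E\sum_gk_gw_g=B+\alpha-\tfrac12,\qquad E\sum_gw_g^2=Q .
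\end{equation}
\item[(H3)] The function $\omega^2=AQ-B^2$ vanishes at $p_c$ and is positive for $p>p_c$. Moreover, $A(p_c)>0$ and $B(p_c)<0$.
\end{enumerate}
We set
\begin{equation}\label{rho}
\varrho(p)=\frac{4}{\sqrt A}\Big(\big(\tfrac12-B\big)\bar k+A\bar w\Big),\qquad\varrho=\varrho(p_c).
\end{equation}

We construct the schemes for all $p$ from one sequence $\cG$ of independent uniform variables, drawing each pattern by inverting its distribution function. Let $\cF_n$ be generated by the variables used up to time $n$. By (H1), for fixed $M$ the history up to time $M$ agrees with the critical history with probability tending to one as $p\to p_c$.

We will prove Proposition~\ref{critical} and Theorems~\ref{below} and~\ref{main} for every growth scheme, with the convergence holding jointly with $\cG$.

\subsection{The four models}

For preferential attachment, let $\chi=2m+\delta$ and give vertex $i$ the weight $(\deg i+\delta)/\chi$. The degree counts deleted edges as well. Each edge of the new vertex either chooses a fresh uniform point of $\Omega_n$ or, with probability $O(1/n)$, repeats the endpoint of one of the earlier edges of that vertex. Group $1$ consists of the fresh points that receive a retained edge. Every other fresh point forms its own group. Each edge adds $1/\chi$ to the weight of the group of its endpoint, and the new vertex adds $\nu/\chi$ to $w_1$.

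If there are no repeats, then $k_1$ is binomial with parameters $m$ and $p$, we have $w_1=(\nu+k_1)/\chi$, and there are $m-k_1$ further groups of weight $1/\chi$. Hence $\alpha=1$, $\bar k=mp$, $\bar w=(\nu+mp)/\chi$ and
\[
A=m(m-1)p^2,\qquad \chi B=A+m\nu p-\delta/2,\qquad\chi^2Q=A+2m\nu p+\nu^2+m .
\]
This gives the polynomial $\omega^2$ of Section~\ref{models}. At $p_c$ we have $\chi B=\sqrt A\big(\sqrt A-\sqrt{\nu(\nu+1)}\big)<0$.

For uniform attachment there is one group, with $w_1=1$ and $k_1$ binomial. Thus $A=m(m-1)p^2$, $B=mp-1/2$ and $Q=1$.

In the CHKNS model, outside an event of probability $O(1/n)$, we have $(k_1,w_1)=(0,1)$, and with probability $p$ there is a second group with $(k_2,w_2)=(2,0)$. Thus $A=2p$, $B=-1/2$ and $Q=1$.

For the $\gamma$-model we first take the edge probabilities to be $1-\exp(-p\,i^{-\gamma}j^{\gamma-1})$. We return to the original probabilities in Section~\ref{sec63}. Let $H_n=\sum_{i\le n}i^{-\gamma}$, and give vertex $i$ the weight $ni^{-\gamma}/H_n$. There is one group, with $w_1=n(n+1)^{-\gamma}/H_n$ and with $k_1$ Poisson of mean $p(n+1)^{\gamma-1}H_n$. Since $H_n=n^{1-\gamma}/(1-\gamma)+O(1)$ and $\gamma<1/2$, (H2) holds with
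\[
\alpha=1-\gamma,\qquad A=\frac{p^2}{(1-\gamma)^2},\qquad B=p+\gamma-\tfrac12,\qquad Q=(1-\gamma)^2.
\]

In all four cases (H1)--(H3) hold, and the clusters correspond to the components of the graph.

\subsection{First and second moments}

For $Y\subset\Omega_n$, define its \emph{mass} $x(Y)$ to be $\sqrt{A/n}$ times its weight, and let $v(Y)=|Y|/\sqrt n$. Products of consecutive stretching factors are bounded below, because $\alpha_n\le1+O(n^{-1/2})$. Therefore (H1) gives
\begin{equation}\label{vx}
v(Y)\le Cx(Y).
\end{equation}
With sums running over the clusters $\cK$ at time $n$, let
\begin{equation}\label{sums}
S_r=\sum x(\cK)^r,\quad S=S_2,\quad h=S_3^{1/3},\quad u=S+B,\quad R=\frac{\bar k}{\sqrt A}+\sum x(\cK)v(\cK).
\end{equation}
Every cluster has mass at most $h$.

A \emph{family} starts at some time as a union of clusters. At each later time it is the union of the clusters that contain them. We write $y$ and $z$ for the values of $x$ and $v$ on a family.

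To \emph{cut} the scheme at time $M$ is to replace its partition by a finer one, and then to continue with the same patterns and points. The cut process refines the original one at all later times. The estimates in this section and the next hold from any partition, and so apply to cut processes.

For an adapted process $U$, write
\[
\D U=nE[U_{n+1}-U_n\mid\cF_n],\qquad \V U=nE[(U_{n+1}-U_n)^2\mid\cF_n].
\]
For a stopping time $\zeta\ge M$, Doob's inequality gives
\begin{equation}\label{doob}
E\sup_{M\le n\le\zeta}|U_n-U_M|\le E\sum_{M\le n<\zeta}\frac{|\D U|}n+2\bigg(E\sum_{M\le n<\zeta}\frac{\V U}n\bigg)^{1/2}.
\end{equation}

\begin{Lemma}\label{moments}
Fix $\Lambda$, and let $\eps=n^{-1/2}$. If $S\le\Lambda$, then
\begin{align}
\D u&=u^2+\omega^2-S_4+O(\eps),&\V u&=O(h^6+\eps),\label{du}\\
\D S_3&=3uS_3+O(h^5+\eps),&\V S_3&=O(h^8+\eps),\label{dS}\\
\D R&=(u-\tfrac12)R+\tfrac14\varrho(p)+O(h^4+\eps),&\V R&=O(h^6+\eps),\label{dR}
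\end{align}
and every family satisfies
\begin{equation}\label{yupper}
\D y\le y(u+C\eps).
\end{equation}
If also $y\le\Lambda$, then
\begin{align}
\D y&=y\big(u+O(yh+\eps)\big),&\V y&=O\big(y(h^3+\eps)\big),\label{dy}\\
\D z&=-\tfrac12z+y\big(R+O(yh+\eps)\big),&\V z&=O\big(y(h^3+\eps)\big).\label{dz}
\end{align}
\end{Lemma}

\begin{proof}
The stretching and the change of normalization multiply $x$ by $1+(\frac12-\alpha)/n+O(\eps^3)$, and $v$ by $1-1/(2n)+O(\eps^4)$. This contributes $r(\frac12-\alpha)S_r$ to $\D S_r$, and similarly for the other quantities. Its contribution to $\V$ is within the stated errors. It remains to study the increments before this rescaling.

Condition on the pattern, and let $\xi_1,\dots,\xi_k$ be the masses of the clusters containing the points. They are independent and at most $\sqrt\Lambda$. Say that two points \emph{collide} if they lie in the same cluster. Then
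\begin{equation}\label{pick}
E\xi_i^r=\frac{\eps S_{r+1}}{\sqrt A},\qquad E[\xi_i^r;\ i\text{ and }j\text{ collide}]=\frac{\eps^2S_{r+2}}A .
\end{equation}
The new pieces have masses $\beta_g=\eps\sqrt A\,w_g$, with sum $\beta=O(\eps)$. The conditional bounds below carry polynomial factors in $k$, which we suppress in view of (H1).

If there is no collision, $S_r$ increases by
\[
I_r=\sum_g\bigg[\Big(\beta_g+\sum_{i\in g}\xi_i\Big)^r-\sum_{i\in g}\xi_i^r\bigg].
\]
In the expansion of $I_r$, each factor $\beta_g$ and each distinct variable $\xi_i$ contributes a factor $\eps$ to the expectation. By \eqref{coef} and \eqref{pick},
\begin{align*}
nEI_2&=AQ+2(B+\alpha-\tfrac12)S+S^2+O(\eps),\\
nEI_3&=3(B+\alpha-\tfrac12+S)S_3+O(\eps).
\end{align*}
The probability that more than one pair collides is $O(\eps^3)$. If only $i$ and $j$ collide, the increment is
\[
I_r-(2^r-2)\xi_i^r\mathbf 1_{\{i,j\text{ in the same group}\}}+O\Big(\eps+\sum_{l\ne i,j}\xi_l\Big).
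\]
Indeed, the true increment vanishes when all the $\beta_g$ and the other $\xi_l$ are set to zero. By \eqref{pick}, collisions therefore add $-(2^{r-1}-1)S_{r+2}+O(\eps)$ to $\D S_r$. This proves the formulas for $\D u$ and $\D S_3$.

The increment of $S_r$ is nonnegative. It can only increase if all the new pieces and all the clusters that were hit are merged together. For $r=2,3$ it is therefore
\[
O\Big(\beta^r+\beta\sum_i\xi_i^{r-1}+\sum_{i\ne j}\xi_i^{r-1}\xi_j\Big),
\]
and its second moment is $O(\eps^3+\eps^2S_{2r-1}S_3)$. This bounds $\V u$ and $\V S_3$.

Let $P=R-\bar k/\sqrt A$. The same expansion shows that $n$ times the expected increment of $P$ is
\[
\sqrt A\,\bar w+(B+\alpha-\tfrac12+S)P+\frac{\bar kS}{\sqrt A}+O(h^4+\eps).
\]
The rescaling adds $-\alpha P$. By \eqref{vx}, the increment of $P$ is at most $C$ times that of $S$. This gives \eqref{dR}.

For a family $Y$, let $g(i)$ be the group of point $i$, and put
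\[
J=\sum_i\mathbf 1_{\{i\in Y\}}\Big(\beta_{g(i)}+\sum_{j\in g(i),\,j\ne i}\xi_j\mathbf 1_{\{j\notin Y\}}\Big).
\]
Then
\[
nEJ=y\Big(B+\alpha-\tfrac12+S-\sum_{\cK\subset Y}x(\cK)^2+O(\eps)\Big),\qquad nEJ^2=O\big(y(h^3+\eps)\big).
\]
The increment of $y$ equals $J$ except on two events. The first is that a point lies in $Y$ and two points outside $Y$ collide. It has probability $O(y\eps^3)$. Outside this event the increment is at most $J$, which proves \eqref{yupper} and the bound on $\V y$. The second event is that two points lie in $Y$. It changes the expectation by $O(y^2\eps^3)$. Since $\sum_{\cK\subset Y}x(\cK)^2\le yh$, we obtain \eqref{dy}.

For \eqref{dz}, replace $\beta_g$ in $J$ by $\eps\mathbf 1_{\{g=1\}}$, and $\xi_j$ by the value of $v$ on the same cluster. Then use \eqref{vx}.
\end{proof}

\section{The evolution while all clusters are small}\label{sec3}

\subsection{Bounded intervals of time}

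We first record a law of large numbers on bounded intervals of the time $\log n$.

\begin{Lemma}\label{fluid}
Let $p\to p_c$ and $M\to\infty$. Start at time $M$ from deterministic configurations with $u_M\to d$ and $S_3(M)\to0$. Fix $T>0$ with $dT<1$, and write
\[
\phi(t)=\frac1{1-dt},\qquad t=\log(n/M).
\]
The following hold in probability, uniformly for $0\le t\le T$.
\begin{enumerate}
\item[(i)] We have $u_n-d\phi(t)\to0$ and $S_3(n)\to0$.
\item[(ii)] If a family satisfies $y_M=O(1)$ and $(S_3(M)+M^{-1/2})/y_M\to0$, then $y_n/y_M-\phi(t)\to0$.
\item[(iii)] If moreover $d=0$, then $|z_n/y_M-\varrho|\le Ce^{-t/3}+o(1)$, where $C$ depends only on the scheme.
\end{enumerate}
\end{Lemma}

\begin{proof}
Stop when $u$ or $y/y_M$ first exceeds a constant larger than $(1+|d|)\sup_{t\le T}\phi(t)$. Before this time, \eqref{dS} gives $\D S_3\le C(S_3+M^{-1/2})$. Hence $e^{-C't}(S_3+M^{-1/2})$ is a supermartingale for a suitable $C'$. It follows that $\sup S_3/(S_3(M)+M^{-1/2})$ is tight, and we may also stop when this ratio exceeds a large constant.

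Up to these times, for each of $u$, $R$, $y/y_M$ and $z/y_M$, both $\V$ and the error term in $\D$ tend to zero uniformly. By Doob's inequality and Gronwall's lemma, these four processes stay close to the solution of
\[
u'=u^2,\qquad R'=(u-\tfrac12)R+\tfrac14\varrho,\qquad y'=uy,\qquad z'=-\tfrac12z+yR
\]
with the same initial values. In particular, the first stopping time is reached with probability tending to zero. This proves (i) and (ii).

If $d=0$, the limiting solution has $u=0$ and $y=1$. Then
\[
z(t)=\varrho+(z(0)-\varrho)e^{-t/2}+(R(0)-\varrho/2)te^{-t/2}.
\]
By \eqref{vx}, and because $S(M)\to|B(p_c)|$, the values $z(0)$ and $R(0)$ are bounded by constants of the scheme. This proves (iii).
\end{proof}

\subsection{The sine martingales}

We now consider intervals whose length is comparable to $L$. On $(0,L)$, the function $\bar u=-\psi'/\psi$ satisfies
\begin{equation}\label{ric}
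\bar u'=\bar u^2+\omega^2=\psi^{-2}.
\end{equation}
Condition on $\cF_M$, and suppose that $u_M=\bar u(s_M)$ for some $s_M\in(0,L)$. For $n\ge M$, put
\[
s_n=s_M+\log(n/M),\qquad\psi_n=\psi(s_n),\qquad\bar u_n=\bar u(s_n).
\]
Choose a cluster at time $M$, and let $y_n$ be the mass of the cluster that contains it at time $n$. Given $K>0$, define
\[
Z^{(1)}_n=\frac{\psi_ny_n}{K},\qquad Z^{(2)}_n=\frac{\psi_n^2(u_n-\bar u_n)}{K^2},\qquad Z^{(3)}_n=\frac{\psi_n^3S_3(n)}{K^3}.
\]

\begin{Lemma}\label{sine}
Assume that $|\omega|\le1/24$ and $\psi_Mh_M\le K/2$. Let $M\le N\le\infty$ be such that $s_n<L$, $\bar u_n\le1$ and $\psi_n\ge K$ for all integers $n\in[M,N]$. Put
\[
\eta=K^2(\bar u_N-u_M)+K^{-6}M^{-1/2}(1+s_M)^6e^{6|\omega|s_M}.
\]
Then for $0<\lambda\le1/2$,
\[
P\Big(\max_{i\le3}\sup_{M\le n\le N}|Z_n^{(i)}-Z_M^{(i)}|>\lambda\;\Big|\;\cF_M\Big)\le\frac{C\sqrt\eta}{\lambda},
\]
where $C$ depends only on the scheme.
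\end{Lemma}

\begin{proof}
We may assume that $\eta\le1$. Let $\zeta$ be the minimum of $N$ and the first time at which $|Z^{(2)}|>1$ or $Z^{(3)}>1$. Write $b=K/\psi_n\le1$. Before $\zeta$ we have $|u-\bar u|\le b^2$, $y\le h\le b$ and $S\le2+|B|$. Also $B\le\bar u_n\le1$, so that
\[
\frac{\psi_{n+1}}{\psi_n}=1-\frac{\bar u_n}n+O(n^{-2}),\qquad\bar u_{n+1}-\bar u_n=\frac{\bar u_n^2+\omega^2}n+O(n^{-2}).
\]
Let $U^{(1)}=y$, $U^{(2)}=u-\bar u$ and $U^{(3)}=S_3$. Lemma~\ref{moments} gives, before $\zeta$,
\[
\D U^{(i)}=i\,\bar u\,U^{(i)}+O(b^{i+2}+\eps),\qquad\V U^{(i)}=O(b^{2i+2}+\eps).
\]
Multiplication by $\psi_n^i$ cancels the linear term. Therefore
\[
|\D Z^{(i)}|+\V Z^{(i)}\le C(b^2+\eps b^{-6}).
\]
By \eqref{ric}, we have $\sum_{M\le n<N}n^{-1}\psi_n^{-2}\le C(\bar u_N-u_M)$. Since $\psi(s)\le se^{|\omega|s}$ and $6|\omega|\le1/4$,
\[
\sum_{M\le n<N}n^{-3/2}\psi_n^6\le CM^{-1/2}(1+s_M)^6e^{6|\omega|s_M}.
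\]
Thus \eqref{doob} bounds the expected maximal deviation of each $Z^{(i)}$ up to $\zeta$ by $C\sqrt\eta$. Finally, $Z^{(2)}_M=0$ and $Z^{(3)}_M\le1/8$. So if no deviation up to $\zeta$ exceeds $\lambda$, then $\zeta=N$. The result follows from Markov's inequality.
\end{proof}

\section{The critical graph and its oldest vertices}\label{sec4}

In this section $p=p_c$, so that $\psi(s)=s$ and $\bar u(s)=-1/s$. Lemma~\ref{sine} cannot be applied from the start. The clusters of the first vertices are not small, and they may even make $u$ positive. We therefore deal with these vertices separately.

\begin{Prop}\label{limits}
Almost surely, the limit
\begin{equation}\label{tau}
\tau=\lim_{n\to\infty}\Big(\log n+\frac1{u_n}\Big)
\end{equation}
exists and is finite, and $(\log n)\bx(n)$ converges in $\ell^3$ to a sequence $\bc\notin\ell^2$.
\end{Prop}

\begin{proof}
Fix a large $M$, and let $K=M^{-1/16}$. Cut the scheme at time $M$ into pieces so small that $\tilde S\le|B|/2$ and $\tilde h\le K|B|/4$, where tildes refer to the cut process. Then $s_M=-1/\tilde u_M$ lies between $1/|B|$ and $2/|B|$. Lemma~\ref{sine} applies with $N=\infty$ and $\eta\le CK^2$. It shows that the event
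\[
E_M=\Big\{\Big|\tilde u_n+\frac1{s_n}\Big|\le\frac{K^2}{s_n^2}\ \text{ and }\ \tilde S_3(n)\le\frac{K^3}{s_n^3}\ \text{ for all }n\ge M\Big\}
\]
has probability at least $1-CM^{-1/16}$. By the Borel--Cantelli lemma, almost surely $E_M$ occurs for all large powers of two $M$.

Call a cluster \emph{old} if it contains part of the weight present at time $M$, and \emph{young} otherwise. The young clusters are the same in the cut and the original processes. Hence the union of the old clusters is also the same. It is a family, with mass $y_n$. Until one of the inequalities defining $E_M$ fails, \eqref{yupper} applied to the cut process gives
\[
E[s_{n+1}y_{n+1}\mid\cF_n]\le s_ny_n\Big(1+\frac{C}{ns_n^2}+\frac C{n^{3/2}}\Big).
\]
The product of the last factors converges. By the supermartingale convergence theorem, $s_ny_n$ is almost surely bounded on $E_M$. On this event the original process therefore satisfies
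\begin{equation}\label{oldyoung}
\sum_{\rm old}x(\cK)=O\Big(\frac1{\log n}\Big),\qquad
u_n-\sum_{\rm old}x(\cK)^2\le-\frac1{s_n}+\frac{K^2}{s_n^2},\qquad
\sum_{\rm young}x(\cK)^3\le\frac{K^3}{s_n^3},
\end{equation}
where the first constant is random. In particular, almost surely
\begin{equation}\label{apriori}
\limsup_{n\to\infty}u_n\log n\le-1,\qquad\sup_nh_n\log n<\infty .
\end{equation}

We can now apply Lemma~\ref{sine} to the original process. Fix $\Lambda\ge1$, and consider the event
\[
F_M=\big\{u_M\le-1/(2\log M),\ h_M\le\Lambda/\log M\big\}.
\]
By \eqref{apriori}, $\liminf_MP(F_M)\to1$ as $\Lambda\to\infty$. On $F_M$, take $s_M=-1/u_M$, which lies between $1/|B|$ and $2\log M$. Take $K=2\Lambda s_M/\log M\le4\Lambda$ and $N=\infty$. The hypotheses of the lemma hold for large $M$, and
\[
\eta\le\frac{8\Lambda^2}{\log M}+\frac{C(\log M)^6}{\sqrt M}\to0 .
\]
Fix a vertex $i$ and a small $\lambda>0$, and let $y_n$ now be the mass of the cluster of $i$. With conditional probability tending to one as $M\to\infty$, we have for all $n\ge M$
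\[
s_n^2|u_n+1/s_n|\le\lambda,\qquad|s_ny_n-s_My_M|\le\lambda .
\]
The first inequality gives $|1/u_n+s_n|\le2\lambda$. Recall that $s_n-\log n$ does not depend on $n$. Since $\lambda$ and $\Lambda$ are arbitrary, both $\log n+1/u_n$ and $y_n\log n$ converge almost surely to finite limits.

Index each cluster by its oldest vertex, and assign the mass zero to the other indices. A vertex that ceases to be the oldest of its cluster never becomes so again. Hence the vector of masses multiplied by $\log n$ converges coordinatewise, to a limit $(W_i)_{i\ge1}$. By the last inequality in \eqref{oldyoung}, the $\ell^3$ norm of its coordinates beyond $M$ is asymptotically at most $M^{-1/16}$, for all large powers of two $M$. So the convergence holds in $\ell^3$. Decreasing rearrangement is a contraction in $\ell^3$, and we let $\bc$ be the rearrangement of $(W_i)$.

It remains to show that $\bc\notin\ell^2$. By \eqref{tau},
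\[
u_n=-\frac1{\log n}-\frac{\tau+o(1)}{(\log n)^2}.
\]
For the clock $s_n$ of the cut process,
\[
-\frac1{s_n}=-\frac1{\log n}-\frac{\log M-s_M+o(1)}{(\log n)^2}.
\]
Substitute these into the middle inequality of \eqref{oldyoung}, multiply by $(\log n)^2$, and let $n\to\infty$. On $E_M$ we obtain
\[
\sum_{i\le M}W_i^2\ge\log M-\tau-\frac2{|B|}-1 .
\]
Now let $M\to\infty$ along the powers of two.
\end{proof}

\section{The components below the window}\label{sec5}

The next result carries $\tau$ and $\bc$ across the strip.

\begin{Prop}\label{passage}
Suppose that $p\to p_c$, $n\to\infty$ and $a=L-\log n\to\infty$. Then, in probability,
\begin{equation}\label{pass1}
\|\psi(\log n)\bx(n)-\bc\|_3\to0\qquad\text{and}\qquad u_n\to0 .
\end{equation}
If in addition $p>p_c$ and $a\le\sqrt L$, then, in probability,
\begin{equation}\label{pass2}
\|a\,\bx(n)-\bc\|_3\to0\qquad\text{and}\qquad\frac1{u_n}-a\to\tau .
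\end{equation}
\end{Prop}

\begin{proof}
Choose $K$ so that $\|\bc\|_3<K/4$ with probability close to one. Choose $J$ so that $\sum_{j>J}c_j^3$ is small with probability close to one. Since $\bc\notin\ell^2$, we have $c_J>0$ almost surely. We may therefore fix $\lambda>0$, as small as we wish, with $10\lambda<c_J$ with probability close to one.

Next fix a large $M$. With probability tending to one, the history up to time $M$ is the critical one. As $\omega\to0$, the solution $s_M$ of $\bar u(s_M)=u_M$ converges to the critical value of $-1/u_M$, provided that this value is positive. By Proposition~\ref{limits}, with probability close to one,
\[
|s_M-\log M+\tau|\le\lambda,\qquad\|\psi_M\bx(M)-\bc\|_3\le\lambda,\qquad \tfrac12\log M\le s_M\le2\log M .
\]

We apply Lemma~\ref{sine} with $N=n$. Since $s_n\to\infty$, $L-s_n\to\infty$ and $\omega\to0$, we have $\bar u_n\to0$ and $\psi_n\to\infty$. The function $\psi$ is increasing or concave on $(0,L)$, so it exceeds $K$ on $[s_M,s_n]$. Moreover,
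\[
\limsup\eta\le C\Big(\frac{K^2}{\log M}+\frac{(\log M)^6}{K^6\sqrt M}\Big),
\]
which is as small as we wish for large $M$. Consequently, with probability close to one, the following quantities move by at most $\lambda$ between times $M$ and $n$: the process $\psi^2(u-\bar u)$, the process $\psi^3S_3$, and the process $\psi y$ for each of the $J$ largest clusters at time $M$.

These $J$ clusters remain distinct, because a merger would make one of the processes $\psi y$ jump by more than $2\lambda$. Thus $\psi_n\bx(n)$ has $J$ entries within $2\lambda$ of $c_1,\dots,c_J$, and the sum of the cubes of all its entries is close to $\|\bc\|_3^3$. It is therefore close to $\bc$ in $\ell^3$. Since $\bar u\to0$ uniformly within a bounded distance of $\log n$, we have $\psi_n/\psi(\log n)\to1$. Also $|u_n-\bar u_n|\le\lambda/\psi_n^2$. This proves \eqref{pass1}.

Under the additional hypotheses, $\psi(\log n)=\psi(a)\sim a$, and
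\[
\frac1{\bar u_n}=\frac{\tan(\omega(L-s_n))}\omega=L-s_n+o(1).
\]
Here $L-s_n$ is within $\lambda$ of $a+\tau$. The bound on $u_n-\bar u_n$ gives $|1/u_n-1/\bar u_n|\le\lambda+o(1)$. This proves \eqref{pass2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{critical} and Theorem~\ref{below}]
We show that the convergence in Theorem~\ref{below} holds in probability in our coupling. Proposition~\ref{critical} is then the case $p_n=p_c$. Only the passage from masses to numbers of vertices remains.

Fix $T$ and $J$. Put $M=\lceil ne^{-T}\rceil$ and $\psi=\psi(\log n)$. Then $\psi(\log M)\sim\psi$, $\psi\to\infty$ and $\psi=o(\sqrt M)$. Along a subsequence, \eqref{pass1} holds almost surely at time $M$. Each of the $J$ largest clusters at time $M$ then has mass of order $1/\psi$, while $S_3(M)$ has order $\psi^{-3}$. So Lemma~\ref{fluid} applies to them conditionally on $\cF_M$, with $d=0$.

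With probability tending to one these clusters stay distinct until time $n$, since their masses change by a factor $1+o(1)$ uniformly in time. At time $n$, the $j$th of them satisfies
\[
\psi x=c_j+o(1),\qquad|\psi v-\varrho c_j|\le Ce^{-T/3}c_j+o(1).
\]
By \eqref{vx} and \eqref{pass1}, the other clusters at time $n$ satisfy $\sum(\psi v)^3\le C\sum_{j>J}c_j^3+o(1)$. Now let $T$ and $J$ tend to infinity.
\end{proof}

\section{Convergence to the multiplicative coalescent}\label{sec6}

\subsection{Large clusters among small ones}

Let $\mathcal E$ be the set of pairs $(\bx,S)$ with $\bx\in\ell^2_\downarrow$ and $\|\bx\|_2^2\le S<\infty$, with the topology of coordinatewise convergence. The sets $\{S\le\Lambda\}$ are compact. Convergence in $\mathcal E$ implies convergence of $\bx$ in $\ell^3$, because $\sum_{j>J}x_j^3\le S^{3/2}J^{-1/2}$. Define
\begin{equation}\label{dust}
d(\bx,S)=S-\|\bx\|_2^2+B(p_c).
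\end{equation}
This function is upper semicontinuous. At a limit of configurations, it is the value of $u$ after the macroscopic clusters have been removed.

\begin{Prop}\label{bounded}
Let $p\to p_c$ and $M\to\infty$. Start at time $M$ from deterministic configurations with $(\bx(M),S(M))\to(\bx,S)$ in $\mathcal E$. Let $d=d(\bx,S)$ and $\phi(t)=1/(1-dt)$. Suppose that $\log(N/M)\to T>0$, where $dT<1$. Then $(\bx(N),S(N))$ converges in distribution to the pair $(\bx',S')$ given by
\[
\bx'=\phi(T)\,\MC\big(\bx,T\phi(T)\big),\qquad d(\bx',S')=d\,\phi(T).
\]
If $d=0$, then for every $\lambda>0$, with probability tending to one, all clusters at time $N$ satisfy
\begin{equation}\label{vclose}
|v(\cK)-\varrho\,x(\cK)|\le Ce^{-T/3}x(\cK)+\lambda ,
\end{equation}
where $C$ depends only on the scheme.
\end{Prop}

\begin{proof}
Throughout, $M\le n\le N$ and $t=\log(n/M)$. Choose $J_M\to\infty$ so slowly that $\sum_{j\le J_M}x_j(M)^2\to\|\bx\|_2^2$. Cut the $J_M$ largest clusters into pieces whose squared masses have a sum tending to zero. The cut process has $\tilde u_M\to d$ and $\tilde S_3(M)\to0$.

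Fix $J\ge0$ with $x_j>0$ for $j\le J$. For $j\le J$, let $Y_j$ be the family of the cut process that starts from the pieces of the $j$th cluster. By Lemma~\ref{fluid}, uniformly in probability,
\begin{equation}\label{lln}
\tilde u_n=d\phi(t)+o(1),\qquad\tilde h_n=o(1),\qquad x(Y_j)=x_j\phi(t)+o(1).
\end{equation}

We first find a finite coalescent inside the scheme. While \eqref{lln} holds, a step has two points in $Y_1\cup\dots\cup Y_J$ with probability $O(1/n)$, and three such points with probability $O(n^{-3/2})$. The number of steps with two such points is therefore tight. Only such a step can increase the number of cut clusters lying in two of the families, and it does so by at most one. Since $\tilde h=o(1)$, it follows that
\begin{equation}\label{overlap}
x(Y_i\cap Y_j)=o(1)\qquad\text{for }i\ne j .
\end{equation}

Say that a step \emph{links} $i$ and $j$ if two distinct points of one group fall in $Y_i$ and $Y_j$. By \eqref{coef}, \eqref{lln} and \eqref{overlap}, this has conditional probability $(x_ix_j\phi(t)^2+o(1))/n$. The conditional probability of linking more than one pair is $o(1/n)$. The errors have sum $o(1)$ over $M\le n\le N$. A step-by-step coupling therefore shows that the links converge to independent Poisson processes in $t$, with rates $x_ix_j\phi(t)^2$.

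The links up to time $n$ generate a partition of $\{1,\dots,J\}$. For each block $b$, let $\hat x_b=\phi(t)\sum_{j\in b}x_j$, and let $\hat\bx(n)$ list these numbers in decreasing order. Since $\int_0^T\phi^2=T\phi(T)$,
\begin{equation}\label{skeleton}
\hat\bx(N)\to\phi(T)\,\MC\big((x_1,\dots,x_J,0,\dots),T\phi(T)\big)\qquad\text{in distribution}.
\end{equation}
Put $\hat u_n=d\phi(t)+\|\hat\bx(n)\|_2^2$. We have $\phi'=d\phi^2$. Blocks $b$ and $b'$ merge at rate $\hat x_b\hat x_{b'}+o(1)$, and this increases $\hat u$ by $2\hat x_b\hat x_{b'}$. Hence
\begin{equation}\label{dhat}
\D\hat u=\hat u^2-\|\hat\bx\|_4^4+o(1).
\end{equation}

We next compare this coalescent with the true clusters. Assign each cut cluster in $Y_1\cup\dots\cup Y_J$ to the first family that contains it. For each block $b$, merge the cut clusters assigned to the members of $b$. We obtain a partition $\mathcal P$ that refines the true partition. Its merged parts have masses $\hat x_b+o(1)$. Its other parts have mass $o(1)$, and their squared masses add up to $\tilde S-o(1)$. Therefore
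\begin{equation}\label{compare}
u-\hat u=S-\sum_{Y\in\mathcal P}x(Y)^2+o(1)\ge-o(1),\qquad S_4\ge\|\hat\bx\|_4^4-o(1).
\end{equation}

Choose a deterministic sequence tending to zero that bounds the errors in \eqref{lln} and \eqref{overlap} with probability tending to one. Let $\zeta$ be the first time at which this bound fails or $u>\Lambda$. Before $\zeta$, \eqref{du}, \eqref{dhat} and \eqref{compare} give
\[
\D(u-\hat u)\le C_\Lambda|u-\hat u|+o(1),
\]
where $C_\Lambda$ does not depend on $J$. For fixed $J$, the process $\hat u$ is bounded. So by \eqref{compare}, the negative part of $u-\hat u$ at time $n\wedge\zeta$ has expectation $o(1)$. Initially $u-\hat u\to\sum_{j>J}x_j^2$. Gronwall's lemma now gives
\begin{equation}\label{gron}
\limsup E\big|u_{N\wedge\zeta}-\hat u_{N\wedge\zeta}\big|\le e^{C_\Lambda T}\sum_{j>J}x_j^2 .
\end{equation}

The process $\|\hat\bx(n)\|_2/\phi(t)$ is nondecreasing, and $\MC(\bx,T\phi(T))$ lies in $\ell^2$. By \eqref{skeleton}, we can thus choose $\Lambda$, independently of $J$, so that $\limsup P(\sup_n\hat u_n>\Lambda-1)$ is small. We then choose $J$ so that the right side of \eqref{gron} is small. With probability close to one, it follows that $\zeta>N$ and that
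\[
\theta^2:=S(N)-\sum_{Y\in\mathcal P}x(Y)^2
\]
is small.

For a true cluster $\cK$ at time $N$, let $x^*(\cK)$ be the mass of its largest part in $\mathcal P$. Then
\[
\theta^2\ge\sum_\cK x(\cK)\big(x(\cK)-x^*(\cK)\big)\ge\max_\cK\big(x(\cK)-x^*(\cK)\big)^2 .
\]
So each cluster exceeds its largest part by at most $\theta$, and parts of mass greater than $\theta$ lie in different clusters. Hence $\|\bx(N)-\hat\bx(N)\|_\infty\le\theta+o(1)$. The first assertion follows from this bound, \eqref{skeleton}, \eqref{gron} and the continuity of the law of $\MC$, on letting $\sum_{j>J}x_j^2\to0$.

If $d=0$, Lemma~\ref{fluid}(iii), together with \eqref{vx} and \eqref{overlap}, shows that every part $Y$ of $\mathcal P$ satisfies $|v(Y)-\varrho x(Y)|\le Ce^{-T/3}x(Y)+o(1)$. By \eqref{vx}, passing from a cluster to its largest part changes $v$ by at most $C\theta$. This proves \eqref{vclose}.
\end{proof}

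\subsection{Proof of Theorem~\ref{main}}

Let $\mathcal T=\mathbb Z\cup\{t_1,\dots,t_l\}$. For $t\in\mathcal T$, choose integers $n(t)$ with $\log n(t)-L\to t$ and $n(t_i)=n_i$. Regard $(\bx(n(t)),S(n(t)))$ as an element of the one-point compactification of $\mathcal E$. Every sequence $p\downarrow p_c$ has a subsequence along which these states converge in distribution, jointly for all $t\in\mathcal T$ and jointly with $(\cG,\tau,\bc)$. When the limiting state at time $t$ is finite, write it as $(\bX(t),\Sigma(t))$, and put $d(t)=d(\bX(t),\Sigma(t))$.

Let $t<t'$ be in $\mathcal T$. On the open subset $\{(t'-t)d<1\}$ of $\mathcal E$, Proposition~\ref{bounded} says that the transition kernels converge along every convergent sequence of initial states. The Markov property therefore passes to the limit on this set, by Skorohod's representation theorem. It does so conditionally on any finite part of $\cG$, and hence conditionally on $\cG$. Thus, on the event that the state at time $t$ is finite and $(t'-t)d(t)<1$, the conditional law of the state at time $t'$, given $\cG$ and the past, is that of Proposition~\ref{bounded}. In particular, that state is finite and
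\begin{equation}\label{flow}
d(t')=\frac{d(t)}{1-(t'-t)d(t)} .
\end{equation}

Statement \eqref{pass2} holds however slowly $a$ tends to infinity. It therefore also holds when we first let $p\downarrow p_c$ and then let $a\to\infty$. So the state at time $-a$ is finite with probability tending to one, and
\begin{equation}\label{start}
\frac1{\Sigma(-a)+B(p_c)}-a\to\tau,\qquad\|a\bX(-a)-\bc\|_3\to0
\end{equation}
in probability, as $a\to\infty$ through the integers.

We claim that $d(t)=0$ almost surely for every $t\in\mathcal T$. Since $\bc\notin\ell^2$, \eqref{start} implies that $a^2\|\bX(-a)\|_2^2\to\infty$. Hence, in probability,
\begin{equation}\label{gap}
a\big(1-(a+t)d(-a)\big)=\tau-t+o(1)+a(a+t)\|\bX(-a)\|_2^2\to\infty .
\end{equation}
So the state at time $t$ is almost surely finite, and by \eqref{flow}, with probability tending to one,
\[
d(t)=\frac{d(-a)}{1-(a+t)d(-a)} .
\]
If $d(-a)<0$, this has absolute value at most $1/(a+t)$. If $d(-a)\ge0$, then $a\,d(-a)\le1+o(1)$ by \eqref{start}, and the ratio tends to zero by \eqref{gap}. This proves the claim.

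It follows that $\phi=1$ in every transition. Conditionally on $\cG$, the process $\bX$ is therefore an eternal multiplicative coalescent observed at the times in $\mathcal T$. Moreover, $\Sigma(t)+B(p_c)=\|\bX(t)\|_2^2$. Along a subsequence of values of $a$, the limits \eqref{start} hold almost surely. They exclude the constant processes. By \eqref{entrance}, they also identify the parameters as $(0,\tau,\bc)$. Thus the conditional law of $\bX$ is $\mu(0,\tau,\bc)$, whatever subsequence of values of $p$ was chosen.

Finally, apply \eqref{vclose} between the times $n(-a)$ and $n_i$. This is allowed because $d(-a)=0$ almost surely. The variables $S(n_i)$ are tight and $a$ is arbitrary, so $\max_\cK|v(\cK)-\varrho x(\cK)|\to0$ in probability at time $n_i$. Since $\sum_\cK|v(\cK)-\varrho x(\cK)|^2\le CS(n_i)$, we conclude that
\[
\big\|n_i^{-1/2}\bC(n_i,p)-\varrho\,\bx(n_i)\big\|_3\to0\qquad\text{in probability}.
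\]
This proves the theorem for every growth scheme. \qed

\subsection{The $\gamma$-model and the proof of Corollary~\ref{cor}}\label{sec63}

So far we have treated the $\gamma$-model with edge probabilities $q'_{ij}=1-e^{-q_{ij}}$ in place of $q_{ij}=p\,i^{-\gamma}j^{\gamma-1}$. Let $\mathcal L_n(p)$ be the density of the law of the original graph on $n$ vertices with respect to that of the modified graph. It is a product of independent factors of mean one. Their variances are
\[
\frac{(q_{ij}-q'_{ij})^2}{q'_{ij}(1-q'_{ij})}\le Cq_{ij}^3,\qquad\text{and}\qquad\sum_{i<j}q_{ij}^3\le Cj^{\gamma-2}\quad\text{for each }j .
\]
The last bound is summable in $j$. Hence $\mathcal L_n(p)$ is Cauchy in $L^2$, uniformly for $p$ near $p_c$. For fixed $M$, we have $\mathcal L_M(p)\to\mathcal L_M(p_c)$ in $L^1$ as $p\to p_c$. Therefore $\mathcal L_n(p)$ converges in $L^1$, as $n\to\infty$ and $p\to p_c$, to $\mathcal L_\infty(p_c)$, which is the density of the law of the original infinite critical graph.

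This limit is a function of $\cG$, and our convergence statements hold jointly with $\cG$. They therefore remain true after multiplication by the density. This proves Proposition~\ref{critical} and Theorems~\ref{below} and~\ref{main} for the original $\gamma$-model, with $(\tau,\bc)$ computed from its own critical graph.

\begin{proof}[Proof of Corollary~\ref{cor}]
We have $\omega^2=\sigma(p-p_c)+O((p-p_c)^2)$. If $t_n\to t$, this gives $L(p_n)=\log n-t+o(1)$, and Theorem~\ref{main} applies. If $t_n\to-\infty$, then $L(p_n)-\log n\to\infty$ and $\psi(\log n)\to\infty$, and Theorem~\ref{below} applies.

For any $s_0>1$, the process \eqref{levy} is positive on $[1,s_0]$ once $t$ is large. It then has an excursion of length at least $s_0-1$. So $X_1(t)\to\infty$ in probability as $t\to\infty$. In each of the four models the largest component is stochastically increasing in $p$. The case $t_n\to\infty$ therefore follows from the case of fixed $t$.
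\end{proof}

\end{document}
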